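\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\length}{length}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
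\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\hh}{\widehat{h}}

\begin{document}
\title[Partial ampleness and asymptotic cohomology]{Partial ampleness and
asymptotic cohomology\\of line bundles over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a divisor on a projective variety over any field is $q$-ample if
and only if the asymptotic cohomological functions of degree greater than $q$
vanish near its class. This answers a question of Totaro. The case $q=0$ is the
ampleness criterion of de Fernex--K\"uronya--Lazarsfeld and Murayama. Our
criterion follows from a lower bound of optimal order for asymptotic cohomology,
which we obtain by letting differential operators act on cohomology. We also
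show that the limit superior defining asymptotic cohomology is a limit in
characteristic zero, and that it can fail to be one in every positive
characteristic.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}
Fix a projective variety $X$ of dimension $n>0$ over a field $k$. The growth of
the cohomology of the multiples of an $\RR$-Cartier divisor $L$ is measured by
K\"uronya's \textsl{asymptotic cohomological functions} \cite{Kur06}
\[
  \hh^i(X,L)\coloneqq\limsup_{m\to\infty}
  \frac{h^i\bigl(X,\cO_X(\lceil mL\rceil)\bigr)}{m^n/n!}.
\]
Given a very ample divisor $A$, the divisor $L$ is ample exactly when
$\hh^i(X,L-tA)=0$ for all $i>0$ and all small $t\ge0$. This is a theorem of de
Fernex, K\"uronya, and Lazarsfeld over the complex numbers
\cite[Thm.\ 4.1]{dFKL07}, and of Murayama over an arbitrary field
\cite[Thm.\ B]{Mur21}. It leaves three questions open.
\begin{enumerate}[label=(\Roman*),ref=\Roman*]
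  \item\label{q:partial} What does it mean for $\hh^i$ to vanish near $L$ only
    in degrees $i>q$?
  \item\label{q:size} When the vanishing fails, how large must $\hh^i$ be?
  \item\label{q:limit} Is the limit superior defining $\hh^i$ a limit?
\end{enumerate}
We answer all three, with no assumption on $k$ or on the singularities of $X$.

\medskip
Our main result concerns (\ref{q:partial}). A Cartier divisor $L$ is
\textsl{$q$-ample} if, for every coherent sheaf $\cG$, we have
$H^i(X,\cG\otimes\cO_X(mL))=0$ for all $i>q$ and $m\gg0$. Thus $0$-ample means
ample. See Definition \ref{def:qample} for $\RR$-Cartier divisors.

\begin{alphthm}\label{thm:main}
Let $L$ and $A$ be $\RR$-Cartier divisors on a projective variety $X$ of
dimension $n>0$ over a field, with $A$ ample. For every integer $0\le q<n$, the
following are equivalent:
\begin{enumerate}[label=$(\roman*)$,ref=\roman*]
  \item\label{main:ample} $L$ is $q$-ample.
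  \item\label{main:nbhd} We have $\hh^i(X,D)=0$ for all $i>q$ and all $D$ whose
    class lies in some neighborhood of the class of $L$ in $N^1_\RR(X)$.
  \item\label{main:finite} There are $n-q$ distinct real numbers $t>0$ such that
    $\hh^i(X,L-tA)=0$ for all $i>q$.
  \item\label{main:decay} For every $i>q$, we have
    $\liminf_{t\to0^+}t^{-n}\,\hh^i(X,L-tA)=0$.
\end{enumerate}
\end{alphthm}

Totaro \cite{Tot13} asked whether $(\ref{main:nbhd})$ implies
$(\ref{main:ample})$; see also \cite[\S1]{Kur13}. Besides the case $q=0$, this
was known for $q=n-1$ by Totaro's description of the $(n-1)$-ample cone
\cite[Thm.\ 9.1]{Tot13}, and for simplicial toric varieties in characteristic
zero by work of Broomhead, Ottem, and Prendergast-Smith \cite[\S2]{BOP16}. As far
as we know, it was open even for smooth complex varieties. For $q=0$, conditions
$(\ref{main:finite})$ and $(\ref{main:decay})$ weaken the hypothesis in
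\cite{dFKL07,Mur21}. Neither the number $n-q$ nor the exponent $n$ can be lowered
(Example \ref{ex:sharp}).

\medskip
We deduce Theorem \ref{thm:main} from the following answer to (\ref{q:size}), in
which the constant does not depend on $L$.

\begin{alphthm}\label{thm:bound}
For $X$ and $A$ as in Theorem \ref{thm:main}, there is a constant $c>0$ with the
following property. Let $L$ be an $\RR$-Cartier divisor, let $1\le i\le n$, and
let $t>0$. If $L-tA$ is $i$-ample and $L+tA$ is not $(i-1)$-ample, then
\[
  \hh^i(X,L)\ge c\,t^n.
\]
\end{alphthm}

This is the asymptotic form of a statement about individual line bundles, Theorem
\ref{thm:finite}. The proofs in \cite{dFKL07,Mur21} start from a curve on which
the divisor is negative. That approach is unavailable for $0<q<n-1$, where the
analogue of Kleiman's criterion fails \cite{Tot13}. We instead let differential
operators act on cohomology and adapt Joseph's proof of Bernstein's inequality.
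The proof of Theorem \ref{thm:finite} is the same in all characteristics, and
uses no resolutions, alterations, multiplier ideals, or test ideals.

\medskip
Finally, the answer to (\ref{q:limit}) depends on the characteristic.

\begin{alphthm}\label{thm:limit}
Let $L$ be an $\RR$-Cartier divisor on a projective variety $X$ of dimension
$n>0$ over a field $k$, and let $i\ge0$.
\begin{enumerate}[label=$(\roman*)$,ref=\roman*]
  \item\label{limit:zero} If $\Char k=0$, then the limit superior defining
    $\hh^i(X,L)$ is a limit.
  \item\label{limit:p} If $\Char k=p>0$, then there is a Lipschitz function
    $\varphi\colon\RR\to\RR$ with $\varphi(u+1)=\varphi(u)$ such that
    \[
      h^i\bigl(X,\cO_X(\lceil mL\rceil)\bigr)
      =\varphi(\log_pm)\,\frac{m^n}{n!}+O(m^{n-1}).
    \]
  \item\label{limit:ex} Over every field of positive characteristic, there is a
    Cartier divisor on a smooth projective threefold for which, with $i=2$, the
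    limit does not exist.
\end{enumerate}
\end{alphthm}

The limit was known to exist for $i=0$ and in special cases such as toric
varieties \cite{HKP06}. The problem for $i>0$ is recorded as open by Li
\cite{Li26}, who reduces it from proper schemes to reduced ones. The threefold in
$(\ref{limit:ex})$ is the flag variety of $\mathrm{SL}_3$. The irregular
vanishing of cohomology on this variety in positive characteristic was determined
by Griffith \cite{Gri80}; see also \cite{GR22} and \cite[\S8]{Tot13}.

\subsection*{Outline}
In \S\ref{sect:defs}, we express $q$-ampleness through a partial form of
Castelnuovo--Mumford regularity. The core of the paper is \S\ref{sect:diffops},
where we bound cohomology from below using differential operators. Theorems
\ref{thm:main} and \ref{thm:bound} are proved in \S\ref{sect:criterion}. Theorem
\ref{thm:limit} is proved in \S\ref{sect:limits}, which is independent of
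\S\S\ref{sect:defs}--\ref{sect:criterion}.

\subsection*{Notation}
Varieties are integral, but need not be geometrically integral, and subvarieties
are closed. We write an $\RR$-Cartier divisor as $L=\sum a_jD_j$ with $D_j$
Cartier, and set $\lceil mL\rceil\coloneqq\sum\lceil ma_j\rceil D_j$. This choice
does not affect $\hh^i(X,L)$ \cite[\S3.4]{BGJKM20}. The space $N^1_\RR(X)$ of
numerical classes is finite-dimensional \cite[Prop.\ 2.3]{Cut15}, and
$\lVert\cdot\rVert$ denotes a norm on it. On a variety, the sheaves $\cO_X(D)$
are regarded as subsheaves of the constant sheaf of rational functions. For a
vector $v$, we set $\lvert v\rvert\coloneqq\sum_\nu\lvert v_\nu\rvert$, and
$\ee_\nu$ is the $\nu$th standard basis vector.

\section{Definitions and preliminaries}\label{sect:defs}
\subsection{Partial regularity}
Throughout this subsection, $X$ is a projective scheme of dimension $n>0$ over a
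field, and $\cO_X(1)$ is a very ample line bundle.

\begin{definition}
For a line bundle $M$ and an integer $0\le q\le n$, we set
\[
  r_q(M)\coloneqq\inf\bigl\{r\in\ZZ\bigm\vert H^i(X,M(l))=0\
  \text{for all $i>q$ and $l\ge r$}\bigr\}.
\]
\end{definition}

We have $r_q(M(l))=r_q(M)-l$ and $r_n(M)=-\infty$. For $q<n$, the number $r_q(M)$
is finite, by Serre vanishing and since $H^n(X,M(l))\ne0$ for $l\ll0$.

A coherent sheaf $\cG$ is \textsl{$r$-regular} if $H^i(X,\cG(r-i))=0$ for all
$i>0$. By Fujita's vanishing theorem (see \cite{Fuj83} and
\cite[Thm.\ 1.5]{Kee03}), there is an integer $R\ge1$ such that
\begin{equation}\label{eq:fujita}
  \text{every nef line bundle on $X$ is $R$-regular.}
\end{equation}
The next lemma is standard.

\begin{lemma}\label{lem:reg}
Let $M$ and $N$ be line bundles on $X$.
\begin{enumerate}[label=$(\roman*)$,ref=\roman*]
  \item\label{reg:sheaf} If $\cG$ is $r$-regular, then $H^i(X,\cG\otimes M(l))=0$
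    for all $i>q$ and $l\ge r_q(M)+r+nR$.
  \item\label{reg:nef} If $N$ is nef, then $r_q(M\otimes N)\le r_q(M)+(n+1)R$.
  \item\label{reg:lip} If $q<n$, then
    $\lvert r_q(M\otimes N)-r_q(M)\rvert\le C(1+\lVert N\rVert)$ for a constant
    $C$ independent of $M$ and $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $(\ref{reg:sheaf})$, we may assume that $r=0$. By Mumford's theorem
\cite[\S1.8]{Laz04}, the sheaf $\cG$ is globally generated and $(R-1)$-regular,
and $H^0(\cG)\otimes H^0(\cO_X(R-1))\to H^0(\cG(R-1))$ is surjective. Since
$\cO_X$ is $R$-regular, so is the kernel of $H^0(\cG)\otimes\cO_X\to\cG$.
Iterating gives a left resolution of $\cG$ whose $s$th term is a direct sum of
copies of $\cO_X(-sR)$. The claim follows since $H^{i+s}(X,M(l-sR))=0$ for all
$s\ge0$.

Part $(\ref{reg:nef})$ follows from $(\ref{reg:sheaf})$ and \eqref{eq:fujita}.
For $(\ref{reg:lip})$, apply $(\ref{reg:nef})$ to $N(b)$ and $N^{-1}(b)$, which
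are nef for some integer $b=O(1+\lVert N\rVert)$.
\end{proof}

\subsection{Partially ample divisors}\label{sect:qample}
Now let $X$ be a projective variety of dimension $n>0$ over a field $k$. For
Cartier divisors, $q$-ampleness was defined in \S\ref{sect:intro}; it is called
\textsl{naive} $q$-ampleness in \cite{Tot13}.

\begin{definition}[see {\cite[\S8]{Tot13}}]\label{def:qample}
An $\RR$-Cartier divisor is \textsl{$q$-ample} if it is numerically equivalent to
$aD+A$, where $a>0$ is real, $D$ is a $q$-ample Cartier divisor, and $A$ is an
ample $\RR$-Cartier divisor.
\end{definition}

We fix a very ample line bundle $\cO_X(1)=\cO_X(H)$ that is Koszul-ample in the
sense of \cite[\S1]{Tot13}, as is every large multiple of an ample line bundle.
This condition is needed only to quote the following results.

\begin{theorem}[{\cite[\S6 and Thm.\ 5.1]{Tot13}}]\label{thm:totaro}
Let $M$ be a line bundle on $X$.
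\begin{enumerate}[label=$(\roman*)$,ref=\roman*]
  \item\label{totaro:zero} Suppose that $\Char k=0$ and that $M$ is $q$-ample.
    Then there is $\lambda>0$ such that $H^i(X,M^{m}(-l))=0$ whenever $i>q$,
    $l>0$, and $m\ge\lambda l$.
  \item\label{totaro:p} Suppose that $\Char k=p>0$ and that
    $H^{q+s}(X,M(-n-s))=0$ for all $s\ge1$. Then $H^i(X,M^{p^e}\otimes\cG)=0$
    whenever $i>q$ and $\cG$ is a $p^e$-regular coherent sheaf.
\end{enumerate}
\end{theorem}

For an $\RR$-Cartier divisor $L$, we set
\[
  \rho_q(L)\coloneqq\limsup_{m\to\infty}
  \frac{r_q\bigl(\cO_X(\lceil mL\rceil)\bigr)}{m}.
\]
Suppose $q<n$. By Lemma \ref{lem:reg}$(\ref{reg:lip})$, this number is finite. It
is unchanged if $m$ runs over the real numbers, or if $\lceil mL\rceil$ is
replaced by any Cartier divisors whose classes stay at bounded distance from
$mL$. The same lemma shows that $\rho_q$ is a Lipschitz function on $N^1_\RR(X)$,
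and that
\begin{equation}\label{eq:rho}
  \rho_q(aL)=a\rho_q(L),\qquad \rho_q(L+tH)=\rho_q(L)-t,\qquad
  \rho_q(L+N)\le\rho_q(L)
\end{equation}
for $a>0$, $t\in\RR$, and $N$ nef. For the last inequality, note that
$\lceil mN\rceil+bH$ is nef for some integer $b$ independent of $m$.

\begin{proposition}\label{prop:rho}
A Cartier or $\RR$-Cartier divisor $L$ is $q$-ample if and only if $\rho_q(L)<0$.
In particular, the two definitions agree for Cartier divisors, and the $q$-ample
classes form an open cone.
\end{proposition}

In other words, $q$-ampleness agrees with the uniform $q$-ampleness of
Demailly--Peternell--Schneider \cite{DPS96}. In characteristic zero, this is due
to Totaro.

\begin{proof}
We may assume that $q<n$. First let $L$ be Cartier, and put $M=\cO_X(L)$. If
$\rho_q(L)<0$, then $r_q(M^m)\to-\infty$, and $L$ is $q$-ample by Lemma
\ref{lem:reg}$(\ref{reg:sheaf})$. Conversely, let $L$ be $q$-ample.

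Suppose $\Char k=0$. The Koszul complex on $n+1$ sections of $\cO_X(1)$ without
common zeros shows that vanishing in all degrees $i>q$ for $n+1$ consecutive
twists of a line bundle propagates to all larger twists. Theorem
\ref{thm:totaro}$(\ref{totaro:zero})$ therefore gives
$r_q(M^m)\le-\lfloor m/\lambda\rfloor$ for $m\gg0$, so $\rho_q(L)<0$.

Suppose $\Char k=p>0$. Choose $b\ge0$ such that $M(b)$ is nef, and $m_0\ge1$ such
that $M^{m'}(-b-1)$ satisfies the hypothesis of Theorem
\ref{thm:totaro}$(\ref{totaro:p})$ for all $m'\ge m_0$. Write a large integer $m$
as $p^em'+s$, with $m_0\le m'<pm_0$ and $0\le s<p^e$. For $l\ge-p^e$, we have
\[
  M^m(l)\simeq\bigl(M^{m'}(-b-1)\bigr)^{p^e}\otimes M^s\bigl((b+1)p^e+l\bigr).
\]
The last factor is nef, hence $p^e$-regular once $p^e\ge R$. Thus
$r_q(M^m)\le-p^e<-m/(pm_0)$ for $m\gg0$, and again $\rho_q(L)<0$.

Now let $L$ be $\RR$-Cartier. If $L\equiv aD+A$ as in Definition
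\ref{def:qample}, then $\rho_q(L)\le a\rho_q(D)<0$. If $\rho_q(L)<0$, then the
classes $\xi$ such that $\rho_q(\xi)<0$ and $L-\xi$ is ample form a nonempty open
set. Any rational class in this set shows that $L$ is $q$-ample.
\end{proof}

\section{Differential operators and lower bounds for cohomology}
\label{sect:diffops}
In this section, $k$ is algebraically closed of arbitrary characteristic. We show
that a single cohomology class that survives multiplication by a high power of a
suitable section forces a nearby cohomology group to be large (Proposition
\ref{prop:key}). The operators are constructed in \S\ref{sect:taylor}, and the
rank estimate they satisfy is proved in \S\ref{sect:bernstein}.

\subsection{Operators with uniformly bounded poles}\label{sect:taylor}
We will use commuting elements $x_1,\ldots,x_n$ and operators $\nabla_\alpha$,
indexed by $\alpha\in\NN^n$, such that
\begin{equation}\label{eq:rel}
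  \nabla_0=1\qquad\text{and}\qquad
  \nabla_\alpha x_\nu-x_\nu\nabla_\alpha=\nabla_{\alpha-\ee_\nu},
\end{equation}
where $\nabla_\alpha=0$ if $\alpha\notin\NN^n$. The $\nabla_\alpha$ are not
required to commute with each other. The point of the next lemma is that $G$ does
not depend on $N$.

\begin{lemma}\label{lem:operators}
Let $Y$ be a projective variety with function field $K$, let $G_1$ be an ample
effective Cartier divisor on $Y$, and let
$(x_1,\ldots,x_n)\colon Y\smallsetminus\Supp G_1\to\mathbf{A}^n$ be \'etale. Then
there is a positive multiple $G$ of $G_1$ such that $x_\nu\in H^0(Y,\cO_Y(G))$
for all $\nu$ and the following holds. For every Cartier divisor $N$ on $Y$,
there are $k$-linear maps $\nabla_\alpha\colon K\to K$ satisfying \eqref{eq:rel}
and
\[
  \nabla_\alpha\bigl(\cO_Y(N+sG)\bigr)\subseteq
  \cO_Y\bigl(N+(s+\lvert\alpha\rvert)G\bigr)\qquad\text{for all $s\in\ZZ$.}
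\]
\end{lemma}
\begin{proof}
Write $t=(t_1,\ldots,t_n)$. By \'etaleness, there is a unique $k$-algebra
homomorphism $\theta\colon K\to K[[t]]$ that is the identity modulo $(t)$ and
satisfies $\theta(x_\nu)=x_\nu+t_\nu$. Given $G$, consider the sheaf of subrings
\[
  \cB\coloneqq\prod_{\alpha\in\NN^n}\cO_Y(\lvert\alpha\rvert G)\,t^\alpha
  \subseteq K[[t]].
\]

\begin{step}\label{step:eisenstein}
If $G=2cG_1$ with $c\gg0$, then $\theta(\cO_Y)\subseteq\cB$, and $\theta(g)/g$ is
a unit in $\cB$ for every local equation $g$ of $G_1$.
\end{step}

We follow the classical proof of Eisenstein's theorem on algebraic power series.
It suffices to work on each member $\Spec B$ of a finite affine cover on which
$G_1$ has an equation $g$. Let $y_1,\ldots,y_r$ generate the $k$-algebra $B$, set
$y_0=1/g$, and write $B_g=k[x][Y_0,\ldots,Y_r]/I$. Put
$\delta_j=\theta(y_j)-y_j\in(t)K[[t]]$, so that $f(x+t,y+\delta)=0$ for all
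$f\in I$. Since $\Omega_{B_g/k[x]}=0$, the vectors
$((\partial f/\partial Y_j)(x,y))_j$ for $f\in I$ generate $B_g^{r+1}$. Expanding
the equations and taking $B_g$-linear combinations, we obtain
\[
  \delta_j=\Phi_j(t,\delta),\qquad
  \Phi_j\in(t)+(\Delta)^2\subseteq B_g[t,\Delta_0,\ldots,\Delta_r].
\]
Let $c\ge1$ be such that every $g^c\Phi_j$ has coefficients in $B$, and
substitute $t=g^{2c}u$ and $\delta=g^c\epsilon$. The equations become
$\epsilon_j=\Psi_j(u,\epsilon)$, with
$\Psi_j\in(u)+(\Delta)^2\subseteq B[u,\Delta]$. The $\epsilon_j$ have no constant
term, so induction on the degree in $u$ gives $\epsilon_j\in(u)B[[u]]$. Hence
\[
  \theta(b)\in b+g\cdot(u)B[[u]]\qquad\text{for all $b\in B$.}
\]
We have $B[[u]]=\cB(\Spec B)$, and a section of $\cB$ is a unit whenever its
constant term is. Both claims follow.

\begin{step}
Construction of the operators.
\end{step}

Fix $G$ as in Step \ref{step:eisenstein}, so large that
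$x_\nu\in H^0(Y,\cO_Y(G))$ for all $\nu$ and $H^1(Y,\cO_Y(dG))=0$ for all
$d\ge1$. Let $f_j$ be local equations for $N$ on an open cover $\{U_j\}$, and put
$w_j=\theta(f_j)/f_j\in1+(t)K[[t]]$. Then $w_j/w_{j'}\in\cB(U_j\cap U_{j'})$.

We claim that there is $w\in1+(t)K[[t]]$ such that $w/w_j\in\cB(U_j)$ for all
$j$. Let $d\ge1$, and suppose that the part $w'$ of $w$ of degree less than $d$
has been chosen so that the required condition holds in degrees less than $d$.
For $\lvert\alpha\rvert=d$, let $c_{j,\alpha}$ be the coefficient of $t^\alpha$
in $w'/w_j$. The identity $w'/w_{j'}=(w'/w_j)(w_j/w_{j'})$ shows that
$c_{j',\alpha}-c_{j,\alpha}$ is a section of $\cO_Y(dG)$ on $U_j\cap U_{j'}$.
Since $H^1(Y,\cO_Y(dG))=0$, there is $c_\alpha\in K$ such that
$c_{j,\alpha}-c_\alpha$ is a section of $\cO_Y(dG)$ on $U_j$ for all $j$. Taking
$-c_\alpha$ as the coefficient of $t^\alpha$ in $w$ completes the induction.

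Define the operators by $w\,\theta(f)=\sum_\alpha\nabla_\alpha(f)\,t^\alpha$.
Then \eqref{eq:rel} holds because $\theta(x_\nu f)=(x_\nu+t_\nu)\theta(f)$. If
$h$ is a local equation for $G$ and $b$ is a local section of $\cO_Y$ on $U_j$,
then
\[
  w\,\theta\bigl(f_j^{-1}h^{-s}b\bigr)=f_j^{-1}h^{-s}\cdot\frac{w}{w_j}
  \Bigl(\frac{\theta(h)}{h}\Bigr)^{-s}\theta(b)\in f_j^{-1}h^{-s}\cB,
\]
which is the asserted bound on poles.
\end{proof}

\subsection{A truncated Bernstein inequality}\label{sect:bernstein}
Let $\cD$ be an associative $k$-algebra generated by commuting elements
$x_1,\ldots,x_n$ and elements $\nabla_\alpha$ satisfying \eqref{eq:rel}. Give
$x_\nu$ weight $1$ and $\nabla_\alpha$ weight $\lvert\alpha\rvert$, and let
$\cD_s$ be the span of the words of weight at most $s$.

\begin{lemma}\label{lem:bernstein}
Let $j\ge1$, $m\ge0$, and $l\ge8j+2m$ be integers, and let
$\lambda\colon\cD_l\to k$ be linear with $\lambda(1)\ne0$. If $m>0$, assume also
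that $\lambda(x_1\cD_{l-1})=0$. Then the pairing
\[
  \cD_{4j+m}\times\cD_{4j}\longrightarrow k,\qquad
  (P,Q)\longmapsto\lambda(Px_1^mQ)
\]
has rank at least $\binom{n+j}{n}$.
\end{lemma}

The first two steps below adapt Joseph's proof of Bernstein's inequality; see
\cite[Ch.\ 9]{Cou95}, and see \cite{Bav09,AHJNTW} for versions in positive
characteristic and on some singular rings. The factor $x_1^m$ is what will let us
treat arbitrary singularities.

\begin{proof}
Set $\ad_\nu(P)=Px_\nu-x_\nu P$. This is a derivation mapping $\cD_s$ into
$\cD_{s-1}$.

\begin{step}\label{step:simple}
Let $T=\sum_{\lvert\alpha\rvert\le j}f_\alpha(x)\nabla_\alpha$, where the
$f_\alpha$ are polynomials of degree at most $j$, not all zero. Then $1$ lies in
the span of $\cD_{2j}T\cD_{2j}$.
\end{step}

Choose $\alpha$ with $f_\alpha\ne0$ and $\lvert\alpha\rvert$ maximal. Then
$\ad_1^{\alpha_1}\cdots\ad_n^{\alpha_n}(T)=f_\alpha(x)$, so $f_\alpha(x)$ lies in
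the span of $\cD_jT\cD_j$. Now consider
$\Theta=\sum_\beta\nabla_\beta t^\beta\in\cD[[t]]$. It is invertible, and the
coefficient of $t^\beta$ in $\Theta^{-1}$ lies in $\cD_{\lvert\beta\rvert}$. By
\eqref{eq:rel}, we have
\[
  \Theta f_\alpha(x)\Theta^{-1}=f_\alpha(x+t).
\]
If $x^\beta$ is a monomial of maximal degree in $f_\alpha$, then the coefficient
of $t^\beta$ on the right is a nonzero scalar. Thus $1$ lies in the span of
$\cD_jf_\alpha(x)\cD_j$.

\begin{step}\label{step:joseph}
The pairing $\lambda(PQ)$ on $\cD_{4j}\times\cD_{4j}$ has rank
$r\ge\binom{n+j}{n}$.
\end{step}

The left and right kernels of this pairing meet $\cD_{2j}$ in subspaces $V_1$ and
$V_2$ of codimension at most $r$. For $T\in\cD_{2j}$, the form
$(P,Q)\mapsto\lambda(PTQ)$ descends to $\cD_{2j}/V_1\times\cD_{2j}/V_2$. We get a
linear map from the space of tuples $(f_\alpha)$ in Step \ref{step:simple}, of
dimension $\binom{n+j}{n}^2$, to a space of bilinear forms of dimension at most
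$r^2$. This map is injective by Step \ref{step:simple}, since $\lambda(1)\ne0$.

\begin{step}
The case $m>0$.
\end{step}

The map $\ad_1\colon\cD_{s+1}\to\cD_s$ is surjective. Indeed, for $P\in\cD_s$, a
telescoping sum gives
\[
  \ad_1\biggl(\sum_{b=0}^s(-1)^b\,\nabla_{(b+1)\ee_1}\ad_1^b(P)\biggr)=P.
\]
Hence every $P\in\cD_{4j}$ equals $\ad_1^m(P')$ for some $P'\in\cD_{4j+m}$. Then
$P-P'x_1^m\in x_1\cD_{4j+2m-1}$, so $\lambda(PQ)=\lambda(P'x_1^mQ)$ for all
$Q\in\cD_{4j}$. The rank in the statement is therefore at least the rank $r$ in
Step \ref{step:joseph}.
\end{proof}

\subsection{Classes that survive on a subvariety}
We can now prove the main result of this section. The subvariety $Z$ may be $X$
itself, and it may lie in the singular locus of $X$.

\begin{proposition}\label{prop:key}
Let $X$ be a projective variety of dimension $n>0$ with a very ample line bundle
$\cO_X(1)$, and let $Z\subseteq X$ be a subvariety. There are integers $a,d\ge1$
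and a nonzero section $g\in H^0(Z,\cO_Z(d))$ with the following property. For
every line bundle $M$ on $X$ and all $i\ge0$ and $j\ge1$, if the composition
\begin{equation}\label{eq:survive}
  H^i\bigl(X,M(-aj)\bigr)\longrightarrow H^i\bigl(Z,M\rvert_Z(-aj)\bigr)
  \xrightarrow{\ g^j\ }H^i\bigl(Z,M\rvert_Z(dj-aj)\bigr)
\end{equation}
is nonzero, then $h^i(X,M)\ge\binom{n+j}{n}$.
\end{proposition}
\begin{proof}
The choices in the first two steps depend only on $X$, $\cO_X(1)$, and $Z$.

\begin{step}
Choice of a birational model.
\end{step}

If $Z=X$, let $\mu\colon Y\to X$ be the normalization, and set $E=Y$. Otherwise,
let $\mu\colon Y\to X$ be the normalized blowup along $Z$, and let $E$ be a prime
divisor with $\mu(E)=Z$. Choose a closed point of $E$ at which $Y$ and $E$ are
smooth, and regular parameters $x_1,\ldots,x_n$ there, with $x_1$ defining $E$ if
$E\ne Y$. There is an ample effective Cartier divisor $G_0$ missing this point
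such that, on the complement of $G_0$, the $x_\nu$ define an \'etale morphism to
$\mathbf{A}^n$, and $\divi(x_1)=E$ if $E\ne Y$.

Since $\mu$ is birational, the conductor of $\cO_X\subseteq\mu_*\cO_Y$ is nonzero
and $\mu(\Supp G_0)\ne X$. For some $a_0\ge1$, there is therefore a divisor
$\Sigma\in\lvert\cO_X(a_0)\rvert$ whose support contains $\mu(\Supp G_0)$, such
that
\begin{equation}\label{eq:conductor}
  \cO_X(-\Sigma)\cdot\mu_*\cO_Y\subseteq\cO_X.
\end{equation}
Let $e$ be the coefficient of $E$ in $\mu^*\Sigma$, with $e=0$ if $E=Y$. For
$b_0\gg0$, the Cartier divisor
\[
  G_1\coloneqq b_0G_0+\mu^*\Sigma-e\divi(x_1)
\]
is ample and effective. Its support does not contain $E$, and
$\Supp G_0\subseteq\Supp G_1\subseteq\Supp\mu^*\Sigma$. Let $G$ be the multiple
of $G_1$ given by Lemma \ref{lem:operators}. Keeping $G$ fixed, we multiply
$\Sigma$, $a_0$, and $e$ by the same large integer. Then \eqref{eq:conductor}
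still holds, and for some integer $b\ge e+1$ we have
\begin{equation}\label{eq:divisors}
  2G\le\mu^*\Sigma\qquad\text{and}\qquad\mu^*\Sigma-e\divi(x_1)\le bG.
\end{equation}

\begin{step}
Choice of $a$, $d$, and $g$.
\end{step}

Let $W\subseteq E$ be the closure of a closed point of the generic fiber of
$E\smallsetminus\Supp G\to Z$. Then $W\to Z$ is surjective and generically
finite, and $G\rvert_W$ is an effective Cartier divisor that does not dominate
$Z$. Hence, for some $d_1\ge1$, there is a nonzero $g_1\in H^0(Z,\cO_Z(d_1))$
whose pullback to $W$ vanishes on the scheme $G\rvert_W$. Multiplication by
$g_1^l$ then maps $\mu_*\cO_W(lG)$ into $(\mu_*\cO_W)(d_1l)$, for every $l\ge0$.

The inclusion $\cO_Z\subseteq\mu_*\cO_W$ splits at the generic point of $Z$.
Thus, for some $d_2\ge1$, there is an $\cO_Z$-linear map
$\tau\colon\mu_*\cO_W\to\cO_Z(d_2)$ with $g_2\coloneqq\tau(1)\ne0$. We set
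\[
  a\coloneqq4a_0,\qquad g\coloneqq g_1^{4(b+e+1)}g_2,\qquad
  d\coloneqq4(b+e+1)d_1+d_2.
\]

\begin{step}
Proof of the lower bound.
\end{step}

Write $M\simeq\cO_X(D)$, and put
\[
  J=4j,\qquad m=eJ,\qquad l=(b+e+1)J,\qquad D'=D-J\Sigma.
\]
Then $\cO_X(D')\simeq M(-aj)$ and $l\ge8j+2m$. Consider the increasing sequence
of sheaves
\[
  \cF_s\coloneqq\mu_*\cO_Y(\mu^*D'+sG),\qquad s\ge0,
\]
of rational functions on $X$, which all contain $\cO_X(D')$. Apply Lemma
\ref{lem:operators} with $N=\mu^*D'$, and let $\cD$ be the algebra of $k$-linear
endomorphisms of the function field generated by the $x_\nu$ and the
$\nabla_\alpha$. Every element of $\cD_s$ defines morphisms
$\cF_{s'}\to\cF_{s+s'}$ of sheaves of $k$-vector spaces, and hence $k$-linear
maps on cohomology. We claim that
\begin{equation}\label{eq:sandwich}
  \cF_J\subseteq\cO_X(D)\qquad\text{and}\qquad
  x_1^m\,\cO_X(D)\subseteq\cF_{bJ}.
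\end{equation}
Indeed, \eqref{eq:divisors} gives $\mu^*D'+JG\le\mu^*(D-\Sigma)$, so the first
inclusion follows from \eqref{eq:conductor}. It also gives
$\mu^*D-m\divi(x_1)\le\mu^*D'+bJG$, which implies the second.

Next, define an $\cO_X$-linear map
\[
  \gamma\colon\cF_l\longrightarrow\cO_X(D')\otimes\cO_Z(dj)
\]
by restricting to $W$, multiplying by $g_1^l$, applying $\tau$, and multiplying
by $g_2^{j-1}$. On the subsheaf $\cO_X(D')$, it is restriction to $Z$ followed by
multiplication by $g_1^lg_2^j=g^j$, so it induces \eqref{eq:survive}. If $m>0$,
then $E\ne Y$, and the section $x_1$ of $\cO_Y(G)$ vanishes on $W$. In that case
$\gamma(x_1\cF_{l-1})=0$.

Suppose \eqref{eq:survive} is nonzero. Choose $\xi\in H^i(X,\cO_X(D'))$ and a
linear form $\eta$ on the target of \eqref{eq:survive} that is nonzero on the
image of $\xi$. Regarding $T\in\cD_l$ as a morphism $\cO_X(D')\to\cF_l$, set
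\[
  \lambda(T)\coloneqq\eta\bigl(H^i(\gamma\circ T)(\xi)\bigr).
\]
By the previous paragraph, $\lambda$ satisfies the hypotheses of Lemma
\ref{lem:bernstein}. For $P\in\cD_{J+m}$ and $Q\in\cD_J$, the inclusions
\eqref{eq:sandwich} show that $Px_1^mQ$ factors as
\[
  \cO_X(D')\xrightarrow{\ Q\ }\cO_X(D)\xrightarrow{\ Px_1^m\ }\cF_l.
\]
So $\lambda(Px_1^mQ)$ is the value of a linear form on $H^i(X,M)$ depending only
on $P$ at a vector depending only on $Q$. The rank of this pairing is thus at
most $h^i(X,M)$, and it is at least $\binom{n+j}{n}$ by Lemma
\ref{lem:bernstein}.
\end{proof}

\section{The criterion for partial ampleness}\label{sect:criterion}
We return to an arbitrary ground field. We first combine Proposition
\ref{prop:key} with d\'evissage to bound the cohomology of a single line bundle,
and then pass to multiples of a divisor.

\subsection{A uniform lower bound}
We allow reducible and nonreduced schemes here. This lets us pass directly to the
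algebraic closure of the ground field.

\begin{theorem}\label{thm:finite}
Let $X$ be a projective scheme over a field whose irreducible components all have
dimension $n>0$, and let $\cO_X(1)$ be very ample. There is a constant $C>0$ such
that, for every line bundle $M$ and all integers $1\le i\le n$ and $j\ge1$,
\[
  r_i(M)\le-Cj\quad\text{and}\quad r_{i-1}(M)>Cj\qquad\Longrightarrow\qquad
  h^i(X,M)\ge\binom{n+j}{n}.
\]
\end{theorem}
\begin{proof}
By flat base change, we may assume that the field is algebraically closed. Call a
triple $(M,i,j)$ \textsl{$C$-small} if $r_i(M)\le-Cj$ and
$h^i(X,M)<\binom{n+j}{n}$. Call a coherent sheaf $\cG$ \textsl{good} if there is
$C>0$ such that
\[
  H^i\bigl(X,\cG\otimes M(l)\bigr)=0\qquad
  \text{for all $C$-small $(M,i,j)$ and all $l\ge Cj$.}
\]
Any larger $C$ then works as well. The theorem follows once $\cO_X$ is good.

We show that every coherent sheaf is good, by induction on the dimension of its
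support, starting with the zero sheaf. Twists and extensions of good sheaves are
good. Every coherent sheaf has a finite filtration whose quotients are twists of
structure sheaves of subvarieties of its support \cite[Prop.\ I.7.4]{Har77}. It
therefore suffices to show that $\cO_Z$ is good for a subvariety $Z$, assuming
that sheaves of smaller dimension are good.

Let $X'$ be an irreducible component of $X$ containing $Z$, with its reduced
structure. Let $a$, $d$, and $g$ be given by Proposition \ref{prop:key} for
$Z\subseteq X'$. Apply Lemma \ref{lem:reg}$(\ref{reg:sheaf})$ with $q=i$ to the
kernels of
\[
  \cO_X\to\cO_{X'},\qquad\cO_{X'}\to\cO_Z,\qquad
  H^0(Z,\cO_Z(1))\otimes\cO_Z\to\cO_Z(1).
\]
We obtain $b\ge0$, independent of $M$ and $i$, such that for $l\ge r_i(M)+b$ the
three maps
\begin{gather}
  H^i\bigl(X,M(l)\bigr)\longrightarrow H^i\bigl(X',M\rvert_{X'}(l)\bigr)
  \longrightarrow H^i\bigl(Z,M\rvert_Z(l)\bigr),\label{eq:restrict}\\
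  H^0\bigl(Z,\cO_Z(1)\bigr)\otimes H^i\bigl(Z,M\rvert_Z(l)\bigr)
  \longrightarrow H^i\bigl(Z,M\rvert_Z(l+1)\bigr)\label{eq:generate}
\end{gather}
are surjective. Let $Z'\subsetneq Z$ be the zero scheme of $g$. By induction,
$\cO_{Z'}$ is good with some constant $C'$. Set $C=\max\{a+b,C'+d\}$, and let
$(M,i,j)$ be $C$-small.

The maps above are surjective for all $l\ge-aj$. The first map in
\eqref{eq:restrict}, for $l=0$, gives $h^i(X',M\rvert_{X'})<\binom{n+j}{n}$. By
Proposition \ref{prop:key} and the second map in \eqref{eq:restrict}, the section
$g^j$ annihilates $H^i(Z,M\rvert_Z(-aj))$. By \eqref{eq:generate}, it annihilates
$H^i(Z,M\rvert_Z(l))$ for every $l\ge-aj$.

On the other hand, the sequence $0\to\cO_Z(-d)\to\cO_Z\to\cO_{Z'}\to0$ shows that
multiplication by $g$ maps onto $H^i(Z,M\rvert_Z(l))$ for $l\ge C'j$. For
$l\ge Cj$, the map
\[
  g^j\colon H^i\bigl(Z,M\rvert_Z(l-dj)\bigr)\longrightarrow
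  H^i\bigl(Z,M\rvert_Z(l)\bigr)
\]
is therefore both surjective and zero. Hence $\cO_Z$ is good.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:bound}}
We use the divisor $H$ and the functions $\rho_q$ from \S\ref{sect:qample}.

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Choose $\varepsilon>0$ such that $A-\varepsilon H$ is nef, and let $C$ be as in
Theorem \ref{thm:finite}. By Proposition \ref{prop:rho} and \eqref{eq:rho},
\[
  \rho_i(L)+\varepsilon t\le\rho_i(L-tA)<0\qquad\text{and}\qquad
  \rho_{i-1}(L)-\varepsilon t\ge\rho_{i-1}(L+tA)\ge0.
\]
Put $M_m=\cO_X(\lceil mL\rceil)$. Then $r_i(M_m)\le-\varepsilon tm$ for all large
$m$, and $r_{i-1}(M_m)>\varepsilon tm/2$ for infinitely many $m$. For large $m$
satisfying both inequalities, Theorem \ref{thm:finite} applies with
$j=\lfloor\varepsilon tm/(2C)\rfloor$ and gives $h^i(X,M_m)\ge j^n/n!$. Thus we
may take $c=(\varepsilon/(2C))^n$.
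\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $L$ is $q$-ample, then $\rho_q(D)<0$ for all $D$ with class near that of $L$.
For such $D$, we have $H^i(X,\cO_X(\lceil mD\rceil))=0$ for $i>q$ and $m\gg0$.
Thus $(\ref{main:ample})$ implies $(\ref{main:nbhd})$, which clearly implies
$(\ref{main:finite})$ and $(\ref{main:decay})$.

Now suppose that $L$ is not $q$-ample. For $t>0$, let $\kappa(t)$ be the least
$i$ such that $L-tA$ is $i$-ample. By Proposition \ref{prop:rho} and
\eqref{eq:rho}, the function $\kappa$ is nondecreasing with values in
$\{q+1,\ldots,n\}$. It therefore has at most $n-q-1$ points of discontinuity. If
$0<s<t$ and $\kappa$ has constant value $i$ on $[t-s,t+s]$, then Theorem
\ref{thm:bound} gives
\[
  \hh^i(X,L-tA)\ge c\,s^n>0.
\]
So the vanishing in $(\ref{main:finite})$ can occur only at a discontinuity of
$\kappa$, and $(\ref{main:finite})$ fails. Moreover, $\kappa$ has a constant
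value $i>q$ on some interval $(0,t_0)$. Taking $s=t/2$ gives
$\hh^i(X,L-tA)\ge c\,(t/2)^n$ for all small $t>0$, so $(\ref{main:decay})$ fails
too.
\end{proof}

\begin{example}\label{ex:sharp}
Let $X=(\PP^1)^n$, let $A$ have multidegree $(1,\ldots,1)$, and let $L$ have
multidegree $(0,\ldots,0,1,2,\ldots,n-q-1)$, with $q+1$ zeros. By the K\"unneth
formula, $H^{q+1}(X,\cO_X(mL-2A))\ne0$ for $m\ge2$, so $L$ is not $q$-ample. Yet
for $t=1,\ldots,n-q-1$, the divisor $L-tA$ has degree zero on one factor, and all
$\hh^i(X,L-tA)$ vanish. Hence the number $n-q$ in Theorem \ref{thm:main} is
optimal. So is the exponent $n$: the zero divisor is not $q$-ample for any $q<n$,
while $\sum_i\hh^i(X,-tA)=n!\,t^n$.
\end{example}

\section{Existence of limits}\label{sect:limits}
It remains to prove Theorem \ref{thm:limit}. We compare the cohomology of $M$ and
$M^p$ by comparing $F_*\cO_X$, where $F$ is the absolute Frobenius morphism, with
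a sum of line bundles. This is modeled on Monsky's proof that Hilbert--Kunz
multiplicities exist \cite{Mon83}. In characteristic zero we combine the
resulting estimates for all large primes, a device that Totaro \cite{Tot13} used
for vanishing theorems.

\subsection{Estimates for the growth of cohomology}
Let $X$ be a projective scheme over an algebraically closed field, with very
ample line bundles $H_1,\ldots,H_s$. For a coherent sheaf $\cG$ and $v\in\ZZ^s$,
write
\[
  \cG(v)\coloneqq\cG\otimes\bigotimes_\nu H_\nu^{v_\nu},\qquad
  B_d(\cG)\coloneqq\max_{\lvert v\rvert\le d}\sum_ih^i\bigl(X,\cG(v)\bigr).
\]
Estimates like the following are well known (cf.\ \cite{Kur06}), but we need to
know what the constants depend on.

\begin{lemma}\label{lem:growth}
If $\dim\Supp\cG\le d$, then for all $v,w\in\ZZ^s$ we have
\begin{align}
  \sum_ih^i\bigl(\cG(v)\bigr)&\le2^dB_d(\cG)\,(1+\lvert v\rvert)^d,
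  \label{eq:size}\\
  \sum_i\bigl\lvert h^i\bigl(\cG(v)\bigr)-h^i\bigl(\cG(w)\bigr)\bigr\rvert
  &\le2^dB_d(\cG)\,\lvert v-w\rvert\,(1+\lvert v\rvert+\lvert w\rvert)^{d-1}.
  \label{eq:lipschitz}
\end{align}
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=0$ being clear. A general section of $H_\nu$
gives an exact sequence $0\to\cG(-\ee_\nu)\to\cG\to\cG_\nu\to0$ with
$\dim\Supp\cG_\nu\le d-1$ and $B_{d-1}(\cG_\nu)\le2B_d(\cG)$. Thus
\[
  \sum_i\bigl\lvert h^i\bigl(\cG(u)\bigr)-h^i\bigl(\cG(u-\ee_\nu)\bigr)
  \bigr\rvert\le\sum_ih^i\bigl(\cG_\nu(u)\bigr)
  \le2^dB_d(\cG)(1+\lvert u\rvert)^{d-1}.
\]
Summing along a shortest lattice path from $v$ to $w$ gives \eqref{eq:lipschitz},
and the case $w=0$ gives \eqref{eq:size}.
\end{proof}

\begin{corollary}\label{cor:generic}
If $\dim X=n>0$, and the coherent sheaves $\cG$ and $\cG'$ are isomorphic on a
dense open subset, then
$h^i(\cG(v))=h^i(\cG'(v))+O((1+\lvert v\rvert)^{n-1})$.
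\end{corollary}
\begin{proof}
Extend the graph of the isomorphism to a coherent subsheaf of $\cG\oplus\cG'$,
and apply \eqref{eq:size} to the kernels and cokernels of its two projections.
\end{proof}

From now on, we fix $i$ and write $f(v)\coloneqq h^i(X,\cO_X(v))$.

\begin{proposition}\label{prop:primes}
Suppose $X$ is a variety of dimension $n>0$ in characteristic zero. There is a
constant $C$ such that, for every $v\in\ZZ^s$ and every prime $p$ that is large
enough in terms of $v$,
\[
  f(pv)\le p^n\bigl(f(v)+C(1+\lvert v\rvert)^{n-1}\bigr).
\]
\end{proposition}
\begin{proof}
Choose a finite surjective morphism $\pi\colon X\to\PP^n$ with
$\pi^*\cO(1)\simeq H_1$. It is generically \'etale. Spread out $X$, $\pi$, and
the $H_\nu$ over the spectrum $S$ of a finitely generated subring of the ground
field. We may assume that the family is flat and projective with integral
geometric fibers, and that on each fiber the $H_\nu$ are very ample and $\pi$ is
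finite and generically \'etale.

Given $v$, shrink $S$ so that all cohomology groups of $\cO(w)$ have constant
dimension on the fibers, for $w=v$ and for all $w$ with $\lvert w\rvert\le n$. By
Chevalley's theorem, $S$ has an $\overline{\mathbf{F}}_p$-point for every large
prime $p$. Let $X_p$ be the fiber over such a point. We have
$B_n(\cO_{X_p})=B_n(\cO_X)$, and the constants $C_1,C_2,C_3$ below depend only on
this number and on $n$.

Sorting monomials by their exponents modulo $p$ shows that $F_*\cO_{\PP^n}$ is a
direct sum of $p^n$ line bundles $\cO(-a)$ with $0\le a\le n$. The natural map
$\cE\coloneqq\pi^*F_*\cO_{\PP^n}\to F_*\cO_{X_p}$ is an isomorphism where $\pi$
is \'etale. Since $X_p$ is integral, we obtain an exact sequence
\[
  0\longrightarrow\cE\longrightarrow F_*\cO_{X_p}\longrightarrow\cQ
  \longrightarrow0,\qquad\dim\Supp\cQ\le n-1.
\]
By the projection formula, the cohomology groups of $(F_*\cO_{X_p})(w)$ and
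$\cO_{X_p}(pw)$ have the same dimensions. Applying \eqref{eq:size} to $\cO_{X_p}$
therefore gives
\[
  B_{n-1}(\cQ)\le B_{n-1}(\cE)+B_{n-1}(F_*\cO_{X_p})\le C_1p^n.
\]
Now \eqref{eq:size} for $\cQ$ and \eqref{eq:lipschitz} for $\cO_{X_p}$ give
\[
  h^i\bigl(\cQ(v)\bigr)\le C_2p^n(1+\lvert v\rvert)^{n-1},\qquad
  h^i\bigl(\cE(v)\bigr)\le p^n\bigl(f(v)+C_3(1+\lvert v\rvert)^{n-1}\bigr).
\]
Finally, $f(pv)\le h^i(\cO_{X_p}(pv))\le h^i(\cE(v))+h^i(\cQ(v))$, where the
first inequality is upper semicontinuity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
For the first two parts, we extend scalars to the algebraic closure, so that $X$
becomes an equidimensional projective scheme. Write each Cartier divisor
appearing in $L$ as a difference of very ample divisors. We then have
$\cO_X(\lceil xL\rceil)\simeq\cO_X(v_x)$ for real $x>0$, where $v_x\in\ZZ^s$
satisfies $\lvert v_x-xv\rvert\le s$ for a fixed $v\in\RR^s$.

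\begin{proof}[Proof of Theorem \ref{thm:limit}$(\ref{limit:zero})$]
The scheme $X$ is reduced, so by Corollary \ref{cor:generic} we may treat its
components separately and assume that it is a variety. Fix $m\ge1$. By the prime
number theorem, we can choose primes $p=p(N)$ with $pm/N\to1$ as $N\to\infty$.
For large $N$, we have
\[
  \lvert v_N-pv_m\rvert\le s+\lvert N-pm\rvert\,\lvert v\rvert+ps\le2sN/m.
\]
Hence \eqref{eq:lipschitz} gives $f(v_N)\le f(pv_m)+C'N^n/m$ for large $N$, with
$C'$ independent of $m$. By Proposition \ref{prop:primes} applied to $v_m$,
\[
  \limsup_{N\to\infty}\frac{f(v_N)}{N^n}\le\frac{f(v_m)}{m^n}+\frac{C''}{m},
\]
with $C''$ independent of $m$. Taking the limit inferior over $m$ finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}$(\ref{limit:p})$]
Choose $e$ such that the $p^e$th power of every nilpotent local section of
$\cO_X$ is zero. For $e'\ge e$, the sheaf $F^{e'}_*\cO_X$ is a module over
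$\cO_{X_{\mathrm{red}}}$, of rank $p^{e'n}\length(\cO_{X,\eta})$ at each generic
point $\eta$. Thus $F^{e+1}_*\cO_X$ and $(F^e_*\cO_X)^{\oplus p^n}$ are
isomorphic on a dense open subset, and Corollary \ref{cor:generic} gives
\[
  f(p^{e+1}w)=p^nf(p^ew)+O\bigl((1+\lvert w\rvert)^{n-1}\bigr).
\]
Take $w=v_{x/p^e}$ and use \eqref{eq:lipschitz}. We find that $g(x)=f(v_x)/x^n$
satisfies $g(px)=g(x)+O(1/x)$ for $x\ge1$. Summing a geometric series, we see
that $\psi(x)=\lim_{a\to\infty}g(p^ax)$ exists, that $\psi(px)=\psi(x)$, and that
$g(x)=\psi(x)+O(1/x)$. By \eqref{eq:lipschitz}, the function $x^n\psi(x)$ is
Lipschitz on $[1,p]$. We may therefore take $\varphi(u)=n!\,\psi(p^u)$.
\end{proof}

The vanishing and nonvanishing in the last part are instances of the results of
\cite{Gri80}. We give a direct argument, since we also need the order of growth.

\begin{proof}[Proof of Theorem \ref{thm:limit}$(\ref{limit:ex})$]
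Let $X\subseteq\PP^2\times\PP^2$ be the smooth threefold defined by
$\omega=x_0y_0+x_1y_1+x_2y_2$, whose canonical bundle is $\cO_X(-2,-2)$. Let
$\cO_X(L)=\cO_X(3,-2)$, and let $r$ be a large power of $p$.

We first show that $H^2(X,\cO_X(a,-b))=0$ if $a\ge r\ge b$. Since
$\sum x_\nu^ry_\nu^r=\omega^r$, we have a complex
\[
  \cO_X(-r,0)\xrightarrow{(x_\nu^r)}\cO_X^{\oplus3}
  \xrightarrow{(y_\nu^r)}\cO_X(0,r).
\]
The first map is the inclusion of a subbundle and the second is surjective. By
taking determinants, the middle cohomology is $\cO_X(r,-r)$. Twist by
$\cO_X(u,u')$, where $u=a-r\ge0$ and $u'=r-b\ge0$. It suffices to show that
\[
  H^1\bigl(\cO_X(u,u'+r)\bigr)=H^2\bigl(\cO_X(u,u')\bigr)
  =H^3\bigl(\cO_X(u-r,u')\bigr)=0.
\]
The first two groups vanish by the restriction sequence from $\PP^2\times\PP^2$.
The third is dual to $H^0(\cO_X(r-u-2,-u'-2))=0$. In particular,
$H^2(X,\cO_X(mL))=0$ for $m=\lfloor r/2\rfloor$.

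Next, suppose that $d_1=2r-a-2$ and $d_2=b-r-2$ satisfy $0\le d_1<r$ and
$d_2\ge0$. By Serre duality and the restriction sequence, $h^2(X,\cO_X(a,-b))$ is
at least the dimension of the kernel of multiplication by $\omega$ on
\[
  H^2\bigl(\PP^2,\cO(-a-3)\bigr)\otimes H^0\bigl(\PP^2,\cO(b-3)\bigr).
\]
Here the first factor is spanned by Laurent monomials in $x_0,x_1,x_2$, a
monomial being zero exactly when some exponent is nonnegative. For a form
$h\in k[x_1,x_2,y_0,y_1,y_2]$ of bidegree $(d_1,d_2)$, the class
$\omega^{r-1}h/(x_0x_1x_2)^r$ lies in this kernel. Its part with $x_0$-exponent
$-1$ is $y_0^{r-1}h/(x_0x_1^rx_2^r)$, which is nonzero for $h\ne0$ because
$d_1<r$. Therefore
\[
  h^2\bigl(X,\cO_X(a,-b)\bigr)\ge(d_1+1)\binom{d_2+2}{2}.
\]
For $m=\lfloor3r/5\rfloor$ and $(a,b)=(3m,2m)$, both $d_1$ and $d_2$ equal
$m/3+O(1)$. We conclude that
\[
  \liminf_{m\to\infty}\frac{h^2(X,\cO_X(mL))}{m^3/3!}=0,\qquad\text{while}\qquad
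  \hh^2(X,L)\ge\frac19.\qedhere
\]
\end{proof}

\end{document}
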